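\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\sm}{\smallsetminus}

\title{Branched covers and nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed smooth manifold of dimension at least two is the quotient of a closed Riemannian manifold of nonpositive sectional curvature by an isometric involution. This settles, in all dimensions, the variable curvature form of Gromov's question about quotients of hyperbolic space. The branch locus is a smooth link whose complement has a complete, finite--volume metric of nonpositive curvature.
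\end{abstract}

\maketitle

\section{Introduction}

A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of nonpositive sectional curvature. A free quotient of such a manifold is aspherical. Once the group is allowed to have torsion, it is much less clear what restrictions remain. In dimension three there are none for orientable manifolds, even in constant curvature.

\begin{theorem}[Hilden--Lozano--Montesinos--Whitten \cite{HLMW}]
Every closed, orientable $3$--manifold is homeomorphic to the quotient of $\mathbb H^3$ by a discrete group of isometries.
\end{theorem}

Gromov asked whether this persists in higher dimensions.

\begin{question}[Gromov; see {\cite[Question 2.1]{PP}}] \label{Q:Gromov}
Is every compact smooth $n$--manifold PL homeomorphic to the quotient of $\mathbb H^n$ by a discrete, cocompact group of isometries?
\end{question}

Stover \cite{Stover} showed that $\mathbb{CP}^2$ is such a quotient. For large $n$, Panov and Petrunin \cite{PPsurvey} conjectured that even the sphere is not. It is then natural to ask whether the expected obstruction comes from the sign of the curvature or from its being constant. That is, what is the answer to Question~\ref{Q:Gromov} if $\mathbb H^n$ may be replaced by any Hadamard manifold? We prove that for closed manifolds it is `yes', and that isotropy groups of order two suffice.

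Throughout, metrics are smooth and Riemannian, and \emph{nonpositively curved} refers to sectional curvature. A \emph{link} in a closed manifold is a closed smooth submanifold of codimension two with trivial normal bundle.

\begin{theorem} \label{thm:main}
Every closed, connected, smooth manifold $M$ of dimension $n\geq 2$ contains a link $L$ with the following property. For every $m \geq 2$ there is a connected $m$--fold cyclic cover $N \to M$, branched along $L$, and a nonpositively curved metric on $N$ invariant under the deck group.
\end{theorem}

Taking $m=2$ and passing to the universal cover of $N$ gives the following.

\begin{corollary} \label{cor:quotient}
Every such $M$ is the quotient of a closed, nonpositively curved manifold by an isometric involution. In particular, $M$ is the quotient of a Hadamard manifold by a discrete, cocompact group of isometries.
\end{corollary}

\begin{remark}
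We do not address Question~\ref{Q:Gromov} in constant curvature. Theorem~\ref{thm:main} itself would be false there. If $M = \mathbb{CP}^2$, then $N$ has signature $m$, because $L$ has trivial normal bundle, whereas closed, oriented hyperbolic $4$--manifolds have signature zero.
\end{remark}

The same construction applies to a second problem. By work of Myers \cite{Myers} and Thurston, every closed, orientable $3$--manifold contains a hyperbolic knot. Ivan\v si\'c \cite{Ivansic} found a hyperbolic link of tori in $S^4$, and Abresch and Schroeder \cite{AS} put finite--volume metrics of negative curvature on complements of totally geodesic submanifolds in hyperbolic manifolds. We obtain an analogue for all manifolds.

\begin{theorem} \label{thm:complement}
The link in Theorem~\ref{thm:main} can be chosen so that $M \sm L$ has a complete, finite--volume metric with sectional curvatures in $[-1,0]$.
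\end{theorem}

The closest earlier results come from hyperbolization. The procedures of Gromov \cite{Gromov}, Davis--Januszkiewicz \cite{DJ} and Charney--Davis \cite{CD} convert $M$ into a manifold with a singular, locally $\mathrm{CAT}(0)$ metric. Such metrics cannot be smoothed in general \cite{DJL,Stadler}. Ontaneda \cite{Ontaneda} smoothed the Charney--Davis construction by using very large arithmetic pieces. He obtains negatively curved manifolds that map to $M$, but the maps are not quotients by group actions. The branched covers of Gromov and Thurston \cite{GT} are Riemannian and have isometric deck groups, but their base is already hyperbolic. More recently, Burns, Gedeon and Ruan \cite{BGR} built metrics on products of spheres whose positive curvature is confined to what they call extended caps. Our proof uses none of these results, and no arithmetic groups.

The idea is to find $M$ first as the boundary of a manifold with corners. Call a Riemannian manifold with corners \emph{right-angled} if each of its facets has a Riemannian product collar. Facets may be disconnected; see \S\ref{S:corners} for our conventions.

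\newcommand{\CornerThm}{Let $M$ be a closed, connected, smooth manifold of dimension $n \geq 2$. There is a right-angled manifold $W$, with $n+1$ facets and at least one vertex, which is nonpositively curved near its boundary and whose rounding is $M \times (-\infty,0]$.}

\begin{theorem} \label{thm:corners}
\CornerThm
\end{theorem}

Rounding the corners creates positive curvature, and we show that it can be confined to a tube around a link. A \emph{hole} is a $2$--disk with any metric that has a product collar. A manifold is \emph{nonpositively curved off $L$} if the components $L_\alpha$ of $L$ have disjoint neighborhoods that are Riemannian products $L_\alpha \times (\text{hole})$, and the curvature is nonpositive outside the interiors of these \emph{tubes}.

\newcommand{\RoundThm}{Let $X$ be a nonpositively curved, right-angled manifold of dimension at least three, with compact boundary and at least one vertex. Then the boundary of its rounding has a metric that is nonpositively curved off a nonempty link.}

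\begin{theorem} \label{thm:rounding}
\RoundThm
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:complement} assuming Theorems~\ref{thm:corners} and \ref{thm:rounding}]
Apply Theorem~\ref{thm:rounding} to a neighborhood of $\partial W$. This gives a metric on $M$ that is nonpositively curved off a nonempty link $L_0$. The boundary of each tube is totally geodesic, so $L_0$ is itself nonpositively curved. Mark four points in each hole, and let $L$ be the resulting four parallel copies of $L_0$.

By Lemma~\ref{lem:surfaces}, the disk with four cone points of order $m$ has a nonpositively curved orbifold metric with a product collar and any given boundary length. Let $S$ be its $\Z/m$--cover with monodromies $1,-1,1,-1$ at the cone points. This is a smooth, connected surface with $m$ boundary circles, which the deck group permutes freely. Glue $m$ copies of the exterior of the tubes to the products $L_\alpha \times S$, equivariantly. The result is the required cover $N$.

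For Theorem~\ref{thm:complement}, replace each hole by a nonpositively curved disk with four hyperbolic cusps, again given by Lemma~\ref{lem:surfaces}. The resulting metric on $M \sm L$ is complete, has finite volume, and has bounded nonpositive curvature. Now rescale.
\end{proof}

\noindent
{\bf Outline of the paper and sketch of the proof.}
Section~\ref{S:prelim} gives $M \times (-\infty,0]$ a corner structure in which every face is a disk, and describes two changes of metric that preserve nonpositive curvature. In Section~\ref{S:faces} we make the faces nonpositively curved, one dimension at a time. Once the $(k-1)$--faces are done, the positive curvature of each $k$--face can be enclosed in a strictly convex sphere (\S\ref{S:cores}). If this sphere is convex enough, it bounds a nonpositively curved disk. The main step, in \S\ref{S:truncation}, is to truncate all faces at once. Truncation keeps the intrinsic metric of each sphere and multiplies its second fundamental form by a definite factor, so finitely many truncations suffice.

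In Section~\ref{S:rounding} we round the corners, merging two facets at a time. Each merge creates new tubes, which may cross the old ones. We remove the crossings using an explicit surface in the $4$--ball, built in \S\ref{S:ball}. The method of assembling a link from tangles in right-angled blocks is used in dimension three by Leininger and Wu \cite{LW}.

\section{Right-angled manifolds and convex functions} \label{S:prelim}

\subsection{Corners} \label{S:corners}

Our manifolds with corners $W$ have compact boundary, written as a finite union of compact \emph{facets} $F_v$, $v \in V$. A point in a corner of codimension $j$ is required to lie in exactly $j$ facets. The \emph{faces} are the nonempty sets $F_\sigma = \bigcap_{v \in \sigma} F_v$, for $\emptyset \neq \sigma \subset V$. The \emph{rounding} of $W$ is obtained by choosing a vector field that points strictly outward along every facet, and pushing $\partial W$ along it to a smooth transverse hypersurface. It is well defined up to diffeomorphism. A \emph{cell} is a manifold with corners whose rounding is a disk. Simple convex polytopes are cells, and so are products of cells. We call $W$ \emph{cellular} if all its faces are cells.

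Every manifold with corners has compatible collars, and hence a right-angled metric. In such a metric, a neighborhood of $F_\sigma$ is a Riemannian product $F_\sigma \times (-\epsilon,0]^\sigma$. Thus faces are totally geodesic and right-angled.

We will often change the metric of one face $F_\sigma$ on a compact subset of its interior. Such a change extends to a right-angled metric on $W$: interpolate in $F_\sigma \times (-\epsilon,0]^\sigma$, using a product of cutoff functions of the collar coordinates that equal $1$ near $0$. Only faces containing $F_\sigma$ are affected.

Prolonging all collars to infinity gives a Riemannian manifold without boundary,
\[ \widehat W = W \cup \bigcup_\sigma F_\sigma \times [0,\infty)^\sigma .\]
Let $x_v$ be the last coordinate on $\widehat F_v \times (-\epsilon,\infty) \subset \widehat W$, and set $x_v = -\infty$ elsewhere. Fix a smooth convex function $\chi$ with $\chi(x) = 0$ for $x \leq 0$ and $\chi(x) = x-1$ for $x \geq 2$. Put
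\[ y_v = \chi(x_v), \qquad f = \sum_v y_v .\]
These functions are smooth and convex on $\widehat W$, and $|df|^2 \leq \dim W$.

Choose a smooth function $\beta$ that vanishes for $x \leq -\epsilon/2$, is positive for $x > -\epsilon/2$, and equals $\chi$ for $x \geq 2$. The vector field $\xi = \sum_v \beta(x_v)\, \partial/\partial x_v$ satisfies
\begin{equation} \label{eq:xi}
\xi y_v = y_v + O(1).
\end{equation}
Suppose $D \subset \widehat W$ is a domain with corners such that $W \subset \Int D$, the set $D \sm \Int W$ is compact, and $\xi$ points strictly outward along every facet of $D$. Then every nonconstant orbit of $\xi$ crosses each of $\partial W$ and $\partial D$ exactly once, so $D$ and $W$ have the same rounding.

\subsection{A cellular structure} \label{S:cellular}

Corner structures dual to triangulations are familiar from Davis's reflection group trick \cite{Davis}. We need the faces to be smoothly standard, so we include a construction. The perturbation of weights is borrowed from computational geometry \cite{CDR}.

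\begin{lemma} \label{lem:cellular}
For every closed smooth $n$--manifold $M$ there is a cellular $W$ whose rounding is $M \times (-\infty,0]$.
\end{lemma}

\begin{proof}
Fix a metric on $M$ and scale it by a large factor. Let $V$ be a maximal $1$--separated set. Given weights $w_v \in [0,1]$, put
\[ h_v(p,t) = \operatorname{dist}(p,v)^2 + w_v - t, \qquad W = \{ h_v \geq 0 \text{ for all } v\} \subset M \times \R .\]
On $W$ we have $t \leq 2$, so $h_v$ can vanish there only within distance $\sqrt 2$ of $v$.

Call $\sigma \subset V$ \emph{$\eta$--good} if $|\sum_{v \in \sigma} a_v\, dh_v| \geq \eta |a|$ for all $a \in \R^\sigma$, at every point $(p,t)$ satisfying $\operatorname{dist}(p,v) \leq 2$ and $|h_v| \leq \eta$ for all $v \in \sigma$. We claim that for some $\eta = \eta(n) > 0$ and all large scale factors, the weights can be chosen to make every $\sigma$ $\eta$--good.

Divide $V$ into classes, whose number depends only on $n$, so that points of the same class are more than $4$ apart. A set containing two points of one class is vacuously good. We choose the weights one class at a time. Suppose all subsets of the earlier classes are $\eta$--good, and let $v$ be in the next class. The set $\{v\}$ is good, and only boundedly many nonempty earlier subsets $\sigma$ lie within distance $4$ of $v$.

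Fix one such $\sigma$ and a small $\eta' > 0$. Implied constants will depend only on $n$ and $\eta$. Suppose that for some value of $w_v$, the set $\sigma \cup \{v\}$ fails to be $\eta'$--good at some point. Since $\sigma$ is $\eta$--good, at that point
\[ dh_v = \sum_{u \in \sigma} b_u\, dh_u + O(\eta'), \qquad b_u = O(1). \]
The $dt$--components give $\sum b_u = 1 + O(\eta')$. Consider the function
\[ \psi = \operatorname{dist}(\cdot,v)^2 - t - \sum b_u h_u .\]
Its differential at that point is $O(\eta')$. When the scale factor is large, all the squared distances have Hessian close to twice the metric, so $\Hess \psi = O(\eta')$ as well. Hence $\psi$ varies by $O(\eta')$ on the bounded region under consideration. Any weight $w_v$ for which $\eta'$--goodness fails satisfies $w_v = -\psi + O(\eta')$ at the point of failure. These weights therefore lie in an interval of length $O(\eta')$. For small $\eta'$ the boundedly many intervals do not cover $[0,1]$, which proves the claim.

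So $W$ is a manifold with corners. The field $\partial/\partial t$ points outward along every facet, and thus the rounding is $M \times (-\infty,0]$. Suppose that for a sequence of scale factors tending to infinity, some face $F_\sigma$ is not a cell. Use normal coordinates $z$ at a point of $\sigma$ and pass to a subsequence. The boundedly many relevant functions $h_v$ converge smoothly to functions $|z-v|^2 + w_v - t$, which are affine in the coordinates $(z, t - |z|^2)$. By uniform goodness, the limiting face is a compact convex polytope that is cut out transversely. Then $F_\sigma$ is eventually diffeomorphic to this polytope, a contradiction.
\end{proof}

\subsection{Two changes of metric} \label{S:changes}

Write $\mathcal R_g(X,Y) = g(R(X,Y)Y,X)$. For a symmetric form $A$, write
\[ \det A(X,Y) = A(X,X)A(Y,Y) - A(X,Y)^2 .\]

\begin{lemma} \label{lem:subtract}
Suppose $|du|_g < 1$, and let $g' = g - du^2$. Then
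\[ \mathcal R_{g'} = \mathcal R_g - \frac{\det \Hess_g u}{1 - |du|_g^2}, \qquad \Hess_{g'} u = \frac{\Hess_g u}{1 - |du|_g^2}. \]
In particular, if $u$ is convex for $g$, then it is convex for $g'$, and $g'$ is nonpositively curved wherever $g$ is.
\end{lemma}

\begin{proof}
The metric $g'$ is induced on the graph of $u$ by the Lorentzian metric $g - dt^2$. The graph is spacelike, with second fundamental form $\Hess_g u/\sqrt{1-|du|_g^2}$. The first formula is the Gauss equation, and the second computes the Hessian of $t$ restricted to the graph.
\end{proof}

The second change turns obtuse corners into right angles. Let $D$ be a domain with corners in a Riemannian manifold $(E,g)$. Assume that near each facet $D_i$, $i \in I$, there is a function $\ell_i$ with nonzero parallel gradient, which is nonpositive on $D$ and vanishes on $D_i$. We call $D$ \emph{obtuse} if, at each corner, the inverse of the Gram matrix of the gradients $\nabla \ell_i$ has nonpositive off-diagonal entries.

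Fix a small $\delta>0$ and a smooth nondecreasing function $\theta$ with
\[ \theta = 0 \text{ on } (-\infty,-\delta], \qquad \theta < \tfrac\pi2 \text{ on } (-\infty,0), \qquad \theta = \tfrac\pi2 \text{ on } [0,\infty). \]
Let $\Gamma(u) = (a(u),z(u))$ be the plane curve with $\Gamma' = (\cos\theta,\sin\theta)$, $a(0) = 0$ and $z(-\delta) = 0$. Define
\[ D' = \{ (p,z) \in D \times \R^I : (\ell_i(p), z_i) = \Gamma(u_i) \text{ for some } u_i \leq 1, \text{ for all } i \}, \]
where the $i$th condition is read as $z_i = 0$ away from $D_i$. Give $D'$ the induced metric, and let $\pi \colon D' \to D$ be the projection.

Near a corner, $D'$ is obtained from $D$ by replacing the collar coordinates $\ell_i$ with the $u_i$. So $D'$ is diffeomorphic to $D$, and $\pi$ takes each face onto the corresponding face. The set $\{0 \leq u_i \leq 1\}$ is a Riemannian product, and hence $D'$ is right-angled.

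\begin{lemma} \label{lem:square}
If $D$ is obtuse and $g$ is nonpositively curved at $\pi(q)$, then $D'$ is nonpositively curved at $q$.
\end{lemma}

\begin{proof}
Write $\theta_i = \theta(u_i)$. The conormal bundle of $D'$ in $E \times \R^I$ is spanned by the forms $\nu_i = \sin\theta_i \, d\ell_i - \cos\theta_i \, dz_i$. Since $d\ell_i$ and $dz_i$ are parallel, $\nabla \nu_i$ restricts to $\theta_i' \, du_i^2$ on $D'$. Let $(G^{ij})$ be the inverse of the Gram matrix of the $\nu_i$. The Gauss equation gives
\[ \mathcal R_{D'}(X,Y) = \mathcal R_g(\pi_*X,\pi_*Y) + \sum_{i<j} G^{ij}\, \theta_i' \theta_j' \, (du_i \wedge du_j)(X,Y)^2 . \]
It suffices to show that $G^{ij} \leq 0$ for $i \neq j$.

If $\theta_i = 0$, then $\nu_i$ is orthogonal to the other conormals, so we may discard these indices. As $\delta$ is small, the remaining facets meet in a corner; let $C$ be the Gram matrix there. Up to multiplication on both sides by a positive diagonal matrix, the Gram matrix of the $\nu_i$ is $C + \operatorname{diag}(\cot^2\theta_i)$. We now use a classical property of inverse $M$--matrices. If $K = C^{-1}$ has nonpositive off-diagonal entries and $t \geq 0$, then so does
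\[ (C + t e_i e_i^T)^{-1} = K - \frac{t\, K e_i e_i^T K}{1 + tK_{ii}} .\]
Indeed, the entries in row and column $i$ are divided by $1 + tK_{ii}$, and the other entries do not increase. Applying this once for each $i$ finishes the proof.
\end{proof}

We will also need to follow convex functions through this construction. Let $P$ be a face of $D$, and let $P'$ be the corresponding face of $D'$. Then $\pi$ identifies the complement of the collars $\{u_i \geq 0\}$ of the facets of $P'$ with $\Int P$, carrying the metric
\begin{equation} \label{eq:stretched}
g|_P + \sum_i b(\ell_i)\, d\ell_i^2 .
\end{equation}
Here $b(a(u)) = \tan^2\theta(u)$, so $b$ is nondecreasing. Let $\Psi$ be the primitive of $b$ that vanishes near $-\infty$.

\begin{lemma} \label{lem:convex}
Let $U$ be convex for $g|_P$ on an open subset of $P$. Suppose that near the $i$th facet, $dU(\nabla^P \ell_i)$ is a constant $c_i \geq 0$. Then $U + \sum c_i \Psi(\ell_i)$ is convex for the metric \eqref{eq:stretched}.
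\end{lemma}

\begin{proof}
The gradient of this function for \eqref{eq:stretched} is $Z = \nabla^P U$. Twice its Hessian is the Lie derivative of \eqref{eq:stretched} along $Z$, which equals $2\Hess U + \sum c_i\, b'(\ell_i)\, d\ell_i^2 \geq 0$.
\end{proof}

\section{Nonpositively curved faces} \label{S:faces}

This section contains the proof of the first of the two ingredients.

\medskip
\noindent
{\bf Theorem~\ref{thm:corners}} {\em \CornerThm}

\subsection{Cores} \label{S:cores}

Let $F$ be a right-angled cell of dimension $k \geq 2$.

\begin{defn}
A \emph{core} for $F$ is a smoothly embedded $k$--disk $B \subset \widehat F$ such that
\begin{enumerate}
\item $\partial B$ has positive definite second fundamental form;
\item $\widehat F$ is nonpositively curved outside $\Int B$; and
\item no geodesic that leaves $B$ orthogonally returns to $B$.
\end{enumerate}
\end{defn}

\begin{lemma} \label{lem:core exists}
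If the facets of $F$ are nonpositively curved cells, then $F$ has a core.
\end{lemma}

\begin{proof}
For each facet $F_v$ of $F$, the extension $\widehat F_v$ is a Hadamard manifold. The squared distance $q_v$ from one of its points has positive definite Hessian. Choose a smooth function $\varphi$ that vanishes on $(-\infty,0]$ and has $\varphi', \varphi'' > 0$ on $(0,\infty)$. On the compact set $K = \{x_v \leq 2 \text{ for all } v\} \subset \widehat F$, put
\[ \rho = \sum_v \varphi(x_v - 1 + \tau q_v), \qquad B = \{\rho \leq \varphi(1/2)\}. \]
Here $\tau > 0$ is small, so each summand vanishes near $x_v = 0$ and extends smoothly by zero. The Hessian of a summand is
\[ \tau \varphi' \Hess q_v + \varphi''\, (dx_v + \tau\, dq_v)^2 ,\]
which is positive definite wherever the summand is positive.

We have $F \subset \Int B$ and $B \subset \Int K$. For small $\tau$ we also have $\xi\rho > 0$ on $\partial B$, since this holds for $\tau = 0$. Thus $B$ is a rounding of $F$, so it is a disk, and (1) holds. The complement of $\Int F$ is covered by the products $\widehat F_v \times [0,\infty)$, which gives (2). Along a geodesic leaving $B$ orthogonally, $\rho$ increases until the geodesic leaves $K$. After that, some $x_v$ stays at least $2$. This gives (3).
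\end{proof}

\begin{lemma} \label{lem:distance}
If $B$ is a core for $F$, then $r = \operatorname{dist}(\cdot,B)$ is smooth and convex on $\widehat F \sm \Int B$, and $r \leq f + \mathrm{const}$.
\end{lemma}

\begin{proof}
By (3), the normal exponential map takes $\partial B \times [0,\infty)$ to the connected manifold $\widehat F \sm \Int B$, and only $\partial B \times \{0\}$ goes to $\partial B$. By (1) and (2), the lengths of the relevant Jacobi fields are convex and increasing. So this map is a local diffeomorphism that does not decrease lengths, and it is therefore a covering. Points of $\partial B$ have one preimage, so it is a diffeomorphism. Its second coordinate is $r$, which is convex because the Jacobi fields increase in length. Finally, every point of $\widehat F$ is within distance $\sum_v \max(x_v,0) \leq f + k$ of the compact set $F$.
\end{proof}

Just outside $B$ the metric has the form $dr^2 + g_r$. To \emph{amplify} the core by $\mu \geq 1$ is to replace this germ with $\mu^{-2} dr^2 + g_r$. This fixes the metric of $\partial B$ and multiplies its second fundamental form by $\mu$.

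\begin{lemma} \label{lem:fill}
For every core $B$ there is a $\mu_0$ with the following property. For all $\mu \geq \mu_0$ and all $\delta > 0$, the disk $B \cup \{r \leq \delta\}$ has a nonpositively curved metric that equals $\mu^{-2} dr^2 + g_r$ near $r = \delta$.
\end{lemma}

\begin{proof}
Identify $B$ with the Euclidean disk of radius $2$, so that $r$ extends smoothly as the radius minus $2$. By (1), $\partial_r g_r > 0$ at $r = 0$. Choose $\eta \in (0,1)$ with $\eta^2 g_{\mathrm{round}} < g_0$. We may then extend $g_r$ smoothly to $r \in (-2,0]$ so that $\partial_r g_r > 0$ throughout, and $g_r = (r+2)^2 g_{\mathrm{round}}$ for $r \leq \eta - 2$. The metric $\bar g = dr^2 + g_r$ is flat for $r \leq \eta-2$ and nonpositively curved for $r \geq 0$. The form $A = \Hess r$ is nonnegative, and $A + dr^2$ is positive definite on the shell $\{\eta - 2 \leq r \leq 0\}$.

Fix a large constant $c$, and choose $\mu_0$ with $\sqrt{1 - \mu_0^{-2}} > \tanh 2c$. Given $\mu \geq \mu_0$, choose $\Theta(r)$ whose derivative is nondecreasing and satisfies
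\[ \Theta' = \begin{cases} 0 & \text{near } r = -2,\\ \tanh (c(r+2)) & \text{on the shell},\\ \sqrt{1-\mu^{-2}} & \text{near } r = \delta. \end{cases} \]
The metric $\bar g - d\Theta^2$ has the required form near $r = \delta$. Since $\Theta$ is convex, Lemma~\ref{lem:subtract} shows that it is nonpositively curved off the shell. On the shell, $\Hess\Theta = \Theta' A + \Theta'' dr^2$, and so
\begin{align*}
\frac{\det \Hess \Theta}{1 - \Theta'^2} &= \frac{\Theta'^2}{1-\Theta'^2} \det A + \frac{\Theta'\Theta''}{1-\Theta'^2} \big( \det(A + dr^2) - \det A \big) \\
&\geq \min\{\sinh^2 (c\eta),\, c \tanh (c\eta)\} \, \det(A + dr^2).
\end{align*}
For $c$ large, depending only on $\bar g$ on the shell, this is at least $\mathcal R_{\bar g}$. Lemma~\ref{lem:subtract} now gives nonpositive curvature there too.
\end{proof}

\subsection{Truncation} \label{S:truncation}

Let $(W,g)$ be cellular and right-angled, of dimension $d$. Since $|df|^2 \leq d$, the tensor
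\[ g_1 = g - \frac{df^2}{2d} \]
is a Riemannian metric on $\widehat W$. By Lemma~\ref{lem:subtract}, it is nonpositively curved wherever $g$ is. For $S \subset V$, an integer $s \geq 0$ and a large number $T$, put
\[ \lambda_v = y_v - \frac{f}{2d}, \qquad \lambda_S = \sum_{v \in S} \lambda_v, \qquad R_s = T(s + \sqrt s), \]
and define
\[ D = \{ \lambda_S \leq R_{|S|} \text{ for all nonempty } S \subset V \} \subset \widehat W. \]
These are the inequalities of a polymatroid \cite{Edmonds}. Their effect is to truncate every face of $W$.

\begin{lemma} \label{lem:truncation}
For large $T$, the set $D$ is a cellular, obtuse domain in $(\widehat W,g_1)$, with the same rounding as $W$. Its faces have the following description.
\begin{enumerate}
\item Each face is defined by the equations $\lambda_{S_i} = R_{|S_i|}$ for a chain $S_1 \subsetneq \dots \subsetneq S_j = S$, and it lies in $\widehat F_S \times (2,\infty)^S$.
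\item This face is diffeomorphic to the product of a convex polytope of dimension $|S| - j$ and a compact domain $P_S \subset \widehat F_S$. The domain $P_S$ contains any given compact set in its interior once $T$ is large.
\item If $j = |S|$, the metric on the face $P_S$ is
\[ g - \frac{df_S^2}{2d - |S|}, \qquad \text{where } f_S = \sum_{v \notin S} y_v. \]
The derivative of $f_S$ along the gradient of the defining function of any facet of $P_S$ is a positive constant near that facet.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $S$ \emph{tight} at a point of $D$ if $\lambda_S = R_{|S|}$ there. We have
\begin{equation} \label{eq:modular}
\lambda_S + \lambda_{S'} = \lambda_{S \cup S'} + \lambda_{S \cap S'}, \qquad R_{|S|} + R_{|S'|} \geq R_{|S \cup S'|} + R_{|S \cap S'|},
\end{equation}
and the inequality is strict unless $S$ and $S'$ are nested. So the tight sets at any point form a chain. If $S$ is tight, $s = |S|$ and $v \in S$, then
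\[ y_v \geq \lambda_v \geq R_s - R_{s-1} > T. \]
This proves (1), and shows that $s \leq d$.

Where $x_v > 2$, the field $\partial/\partial x_v$ is a Killing field of $g_1$, and its $g_1$--dual is the closed form $d\lambda_v$. It is therefore parallel. Hence $\lambda_S$ has parallel gradient $\sum_{v \in S} \partial/\partial x_v$ near its facet. For a chain with cardinalities $s_1 < \dots < s_j$, these gradients are independent, so $D$ is a domain with corners. Their Gram matrix is
\[ C_{ab} = \min(s_a,s_b) - \frac{s_a s_b}{2d}. \]
This is the Dirichlet Green's function of the interval $[0,2d]$, evaluated at the points $s_a$. Its inverse is the matrix of the quadratic form
\[ \sum_{a=0}^{j} \frac{(t_{a+1} - t_a)^2}{s_{a+1} - s_a}, \qquad \text{where } s_0 = 0,\ s_{j+1} = 2d,\ t_0 = t_{j+1} = 0 .\]
So $D$ is obtuse.

On $\widehat F_S \times (2,\infty)^S$, use as coordinates the point of $\widehat F_S$ and the numbers $\lambda_v$, $v \in S$. Then
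\begin{equation} \label{eq:f}
\frac{f}{2d} = \frac{\lambda_S + f_S}{2d - s}.
\end{equation}
Where $S$ is tight, \eqref{eq:modular} shows that the inequalities for subsets and supersets of $S$ imply all the others. The conditions for subsets involve only the $\lambda_v$, $v \in S$, and they define a simple convex polytope on which every $\lambda_v$ exceeds $T$. By \eqref{eq:f}, the condition for a proper superset $S \sqcup U$ reads
\begin{equation} \label{eq:P}
\sum_{v \in U} y_v - \frac{|U|\, f_S}{2d-s} \ \leq\ R_{s+|U|} - R_s + \frac{|U|\, R_s}{2d-s}.
\end{equation}
These inequalities involve only the point of $\widehat F_S$, and they define $P_S$.

Taking $U = \{v \notin S : y_v > 0\}$ bounds $f_S$, so $P_S$ is compact. The right side of \eqref{eq:P} exceeds $T$, which completes (2). By \eqref{eq:xi}, the derivative of the left side along $\xi$ differs from the left side by $O(1)$. For large $T$, the field $\xi$ therefore points outward along every facet of $P_S$. So $P_S$ has the same rounding as $F_S$, and every face of $D$ is a cell. The same argument with $S = \emptyset$ shows that $D$ has the same rounding as $W$.

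If $j = s$, then each $\lambda_v$, $v \in S$, is constant on the face. By \eqref{eq:f}, on the face we have $dx_v = df/2d = df_S/(2d-s)$ for $v \in S$. Substituting in $g_1$ gives the metric in (3). In that metric, the left side of \eqref{eq:P} has gradient $\sum_{v \in U} \partial/\partial x_v$ near its facet. The derivative of $f_S$ along this field is $|U|$.
\end{proof}

\begin{proposition} \label{prop:amplify}
Let $W$ be cellular and right-angled, of dimension $d$, and let $2 \leq k < d$. Suppose that the faces of dimension less than $k$ are nonpositively curved, and that each $k$--face is nonpositively curved or has a core. Then there is a $W'$ with the same properties and the same rounding, such that:
\begin{enumerate}
\item every core in $W'$ lies in the interior of its face, and is a copy of a core in $W$ amplified by
\[ \mu = \left(1 - \frac{1}{4(d+k)}\right)^{-1/2} > 1; \]
\item the facets of $W'$ fall into $d$ families of pairwise disjoint facets.
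\end{enumerate}
\end{proposition}

\begin{proof}
Suppose the $k$--face $F_S$ has a core $B$, with distance function $r$. On $\widehat F_S \sm \Int B$ put
\[ \tilde f_S = \widetilde{\max}\,(r/2 + a,\ f_S), \]
where $a$ is a large constant. Here $\widetilde{\max}$ is a regularized maximum. It is smooth and convex, its partial derivatives are nonnegative with sum $1$, and it equals the maximum when its arguments differ by at least $1$. By Lemma~\ref{lem:distance}, $\tilde f_S$ is smooth and convex, and $|d\tilde f_S|^2 \leq k$. It equals $r/2 + a$ near $\partial B$, and it equals $f_S$ outside a compact set $K_S \supset B$.

Choose $T$ so large that Lemma~\ref{lem:truncation} holds and $K_S \subset \Int P_S$ for all such $S$. Let $W' = D'$ be the right-angled manifold built from $(D,g_1)$ in \S\ref{S:changes}, with $\delta$ small enough that the metric is unchanged near each $K_S$. Facets of $W'$ indexed by distinct sets of the same cardinality are disjoint, which gives (2).

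Consider a face of $W'$ of dimension at most $k$, and let $S$ be the largest set in its chain. The chain has length at least $d-k$, so $\dim F_S \leq k$. If $F_S$ is nonpositively curved, then so are $g$ and $g_1$ on $\widehat F_S \times (2,\infty)^S$. By Lemma~\ref{lem:square}, $W'$ is nonpositively curved along our face. The face is totally geodesic, so it is nonpositively curved as well.

Otherwise $F_S$ is a $k$--face with a core $B$, the chain has length $|S| = d-k$, and our face is $P_S'$. Near $K_S$ its metric is $g - df_S^2/(d+k)$. Outside $\Int B$, replace this metric by
\[ g - \frac{d\tilde f_S^2}{d+k}, \]
and extend it arbitrarily over $B$. This changes the face only on a compact subset of its interior, so the change extends to $W'$ without affecting the other faces of dimension at most $k$.

Near $\partial B$ the new metric is $\mu^{-2} dr^2 + g_r$. It remains to check conditions (2) and (3) in the definition of a core. The new metric is nonpositively curved on $K_S \sm \Int B$ by Lemma~\ref{lem:subtract}, and outside $K_S$ by Lemma~\ref{lem:square}, as before. By Lemmas~\ref{lem:subtract}, \ref{lem:convex} and \ref{lem:truncation}(3), there is a function on $\Int P_S \sm \Int B$ that is convex for the new metric and equals $r/2 + a$ near $\partial B$. It increases along any geodesic leaving $B$ orthogonally, so such a geodesic cannot return to $B$ while it stays in $\Int P_S$. If the geodesic leaves $\Int P_S$, it enters one of the product ends $\{u_i \geq 0\}$, and it remains in that end forever.
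\end{proof}

\subsection{Proof of Theorem~\ref{thm:corners}}

\begin{proof}
Start with the cellular manifold of Lemma~\ref{lem:cellular}, of dimension $d = n+1$, and give it any right-angled metric. Its faces of dimension at most one are flat. Let $2 \leq k \leq n$, and suppose we have arranged that all faces of dimension less than $k$ are nonpositively curved.

By Lemma~\ref{lem:core exists}, every $k$--face has a core. Let $\mu_0$ be large enough for Lemma~\ref{lem:fill} to apply to these finitely many cores. The factor $\mu$ in Proposition~\ref{prop:amplify} depends only on $d$ and $k$. Apply that proposition $j \geq 1$ times, where $\mu^j \geq \mu_0$. Every core is now a copy of one of the original cores, amplified by $\mu^j$, and it lies in the interior of its face. Use Lemma~\ref{lem:fill} to replace the metric on a small neighborhood of each core. All faces of dimension at most $k$ are then nonpositively curved.

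After the step $k = n$, the facets are nonpositively curved, and hence so are their product collars. There is a vertex, because every cell of positive dimension has a proper face. By Proposition~\ref{prop:amplify}(2), we may group the facets into $n+1$ possibly disconnected ones.
\end{proof}

\section{Rounding the corners} \label{S:rounding}

We turn to the second ingredient.

\medskip
\noindent
{\bf Theorem~\ref{thm:rounding}} {\em \RoundThm}
\medskip

We extend the phrase \emph{nonpositively curved off $L$} to right-angled manifolds. In this case $L$ is a compact, right-angled submanifold of codimension two, and each tube $L_\alpha \times H$ meets the boundary in $\partial L_\alpha \times H$. As before, $L$ is nonpositively curved. We may therefore replace a hole $H$ by any right-angled disk of the same boundary length that is nonpositively curved off a finite set. This replaces $L_\alpha$ by parallel copies of itself.

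\subsection{Surfaces} \label{S:surfaces}

We need some standard two-dimensional pieces. They are made with convex warping functions, as in \cite{GT}.

\begin{lemma} \label{lem:surfaces}
\begin{enumerate}
\item Let $S$ be a compact surface with boundary, possibly with cone points or punctures, of negative orbifold Euler characteristic. Then $S$ has a complete, finite-area, nonpositively curved orbifold metric with product collars and prescribed boundary lengths. It is hyperbolic away from a neighborhood of the boundary.
\item For $j = 2,3,6$ there is a right-angled $j$--gon $\Delta_j$ whose sides all have a given length. The hexagon is nonpositively curved, and $\Delta_2$ and $\Delta_3$ are nonpositively curved off a point.
\end{enumerate}
\end{lemma}

\begin{proof}
A metric $dt^2 + h(t)^2 d\phi^2$ is nonpositively curved when $h$ is convex. For (1), take a hyperbolic metric with geodesic boundary circles slightly shorter than required. In each collar, replace $\cosh t$ by a regularized maximum of $\cosh t$ and a constant slightly larger than $1$.

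For (2), glue $j$ Euclidean squares around a common vertex. Near this vertex, $h(t) = jt/4$. If $j = 6$, replace $h$ there by a convex function that has slope $1$ near its zero. If $j \leq 3$, replace $h$ by a convex function that is constant for small $t$, and cap off the resulting cylinder with a hole.
\end{proof}

By (1), any hole can be replaced by a pair of pants and two holes of boundary length $1$. We may thus assume that all holes have boundary length $1$ whenever this is convenient.

\subsection{A surface in the $4$--ball} \label{S:ball}

If two disks $P$ and $Q$ are nonpositively curved off finite sets, then the positive curvature of $P \times Q$ lies along two families of disks that cross. The next proposition finds an embedded surface with the same boundary.

\begin{proposition} \label{prop:ball}
There are right-angled disks $P$ and $Q$ of boundary length $1$, each nonpositively curved off a nonempty finite set, and a right-angled metric on the manifold $P \times Q$, with the following properties.
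\begin{enumerate}
\item The metric is the product metric on each of the facets $\partial P \times Q$ and $P \times \partial Q$.
\item It is nonpositively curved off an embedded surface. The tubes meet the facets in the products of $\partial P$ with the holes of $Q$, and of the holes of $P$ with $\partial Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build the manifold as a family of surfaces over $P$, whose genus changes along circles. Over the holes of $P$, the fiber will have no holes.

\medskip
\noindent
{\bf Step 1: two cobordisms.}
Let $G$ be a right-angled surface, nonpositively curved off a finite set. Suppose its interior contains a flat cylinder $A = S^1 \times [0,\epsilon]$ disjoint from the holes. Take the polygons $\Delta_j$ with sides of length $\epsilon$, and number the sides of $\Delta_6$ cyclically. Glue $S^1 \times \Delta_6$ to $(G \sm \Int A) \times [0,\epsilon]$ along sides $2$ and $6$, so that side $1$ completes the bottom to a copy of $G$. Topologically the result is $G \times I$. We finish it in one of two ways.
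\begin{enumerate}
\item[(I)] Let $H$ be a hole. Glue $H \times [0,\epsilon]$ to side $4$, along $\partial H \times [0,\epsilon]$. This attaches a $2$--handle along $A$. On the top, $A$ has been replaced by two cylinders of width $\epsilon$, each capped with $H$.
\item[(II)] Let $R$ be a right-angled annulus, nonpositively curved off a finite set. Glue $R \times [0,\epsilon]$ to side $4$, along one component of $\partial R \times [0,\epsilon]$. To the other component glue $S^1 \times \Delta_2$, along one side. The result is still $G \times I$ topologically. On the top, $A$ has been replaced by two mirror copies of $R$, with a cylinder of width $\epsilon$ between them and one at each end.
\end{enumerate}
All gluings are along product collars. Except along $\partial G$, the right angles meet in pairs and become straight. So both cobordisms are right-angled, and each is nonpositively curved off a $1$--manifold.

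\medskip
\noindent
{\bf Step 2: the fibers.}
Let $\Pi$ be the pair of pants obtained by doubling $\Delta_6$ along three alternate sides, scaled so that its cuffs have length $1$. We call those three sides the \emph{seams}. Take three copies $\Pi_0,\Pi_1,\Pi_2$. Glue $\Pi_1$ to $\Pi_2$ by the identity along two cuffs $c_1$ and $c_2$. Glue their remaining cuffs to two cuffs of $\Pi_0$, so that the seams joining $c_2$ to those remaining cuffs close up, through a seam of $\Pi_0$, into a simple closed curve $m_2$. Do this so that the resulting surface $G$ is orientable.

Then $G$ is nonpositively curved, of genus two, with one boundary circle. The two seams between $c_1$ and $c_2$ form a simple closed curve $m_1$, disjoint from $m_2$. All four curves have flat cylindrical neighborhoods. The union $m_1 \cup m_2$ does not separate $G$, and
\begin{equation} \label{eq:intersections}
|c_1 \cap m_1| = 1, \qquad |c_1 \cap m_2| = 0, \qquad |c_2 \cap m_2| = 1.
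\end{equation}

Take $\epsilon$ small. Applying (I) along $m_1$ and then along $m_2$ gives a cobordism $C_0$ from $G$ to a disk with four holes. This disk is $Q$.

Next apply (I) along $c_i$, for $i = 1$ or $2$. The top consists of $\Pi_0$ and two mirror copies of an annulus with one hole. Let $R$ be this annulus, with a collar of width $\epsilon$ removed next to $\Pi_0$ and a collar of width $\epsilon/2$ removed at the other end. The top is then also the result of applying (II), with this $R$, to the surface $G_i = \Pi_0 \cup A$. Gluing the two cobordisms along their common top gives a cobordism $C_i$ from $G$ to $G_i$. The two copies of $H \times [0,\epsilon]$ are glued by the identity of $H$ at both ends, so they form a product tube. Note that $G_i$ is nonpositively curved and has no holes. Topologically, $C_i$ is $G \times I$ with a $2$--handle attached along $c_i$.

\medskip
\noindent
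{\bf Step 3: assembly.}
Let $S^1$ have length $1$, and let $H_1,H_2$ be holes of boundary length $1$. Define
\[ Y = (S^1 \times C_0) \ \cup\ (\Pi \times G) \ \cup \bigcup_{i=1,2} \big( (S^1 \times C_i) \cup (H_i \times G_i) \big). \]
Here the three pieces $S^1 \times C_i$ are glued to the three components of $\partial \Pi \times G$, and $H_i \times G_i$ is glued along $S^1 \times G_i$.

The manifold $Y$ is right-angled, with two facets. One is $S^1 \times Q$. The other is $P \times \partial G$, where the disk $P$ consists of $\Pi$, three flat cylinders, $H_1$ and $H_2$. Moreover, $Y$ is nonpositively curved off a surface. Its tubes are the $H_i \times G_i$, together with the products of $S^1$ with the tubes of $C_0$, $C_1$ and $C_2$. These are disjoint, since $G$, $G_1$ and $G_2$ have no holes.

\medskip
\noindent
{\bf Step 4: the topology of $Y$.}
Let $P_0$ be the disk $\Pi \cup H_1 \cup H_2$, and consider the $5$--manifold
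\[ (P_0 \times C_0) \cup (H_1 \times C_1) \cup (H_2 \times C_2), \]
glued along $H_i \times G$. It is a cobordism from $P_0 \times Q$ to $Y$ that is a product along the boundary. Read from $Q$, the cobordism $C_0$ consists of two $1$--handles with belt circles $m_1$ and $m_2$. So the $5$--manifold consists of two $1$--handles and two $2$--handles. The attaching circle of the $i$th $2$--handle meets the belt sphere of the $j$th $1$--handle transversely, in $|c_i \cap m_j|$ points. By \eqref{eq:intersections} and handle cancellation \cite[Theorem 5.4]{Milnor}, the first pair cancels, and then so does the second. Hence $Y$ is diffeomorphic to $P \times Q$, relative to the boundary.
\end{proof}

We continue to write $Y$ for this Riemannian $4$--ball.

\subsection{Merging facets and proof of Theorem~\ref{thm:rounding}}

\begin{lemma} \label{lem:merge}
Let $X$ be right-angled and nonpositively curved off $L$, with facets $F_1,\dots,F_j$, $j \geq 2$. Let $X'$ be obtained by rounding the corner $F_1 \cap F_2$, so that $F_1 \cup F_2$ becomes one facet. Then $X'$ has a right-angled metric that is nonpositively curved off some $L'$. If $L$ meets $\partial X$, or if $F_1 \cap F_2$ meets a third facet, then $L'$ meets $\partial X'$.
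\end{lemma}

\begin{proof}
The corner $\Sigma = F_1 \cap F_2$ is nonpositively curved off $L_\Sigma = L \cap \Sigma$. It has a product neighborhood $\Sigma \times [-\epsilon,0]^2$, compatible with the tubes. Replace the square by $\Delta_3$, gluing two sides of the triangle where the two inner sides of the square were. The third side continues $F_1$ and $F_2$ smoothly. This gives a right-angled metric on $X'$.

We may assume that all holes of $X$ and of $\Delta_3$ have boundary length $1$. The curvature of $X'$ is nonpositive outside two families of tubes. The old tubes have the form $L^+ \times H$, where $L^+$ is a component of $L$ with its corner rounded in the same way. The new tubes have the form $\Sigma \times H'$, where $H'$ is a hole of $\Delta_3$. The two families overlap in products $L_\Sigma \times H \times H'$. We make three replacements:
\begin{enumerate}
\item in the old tubes, away from the overlaps, replace $H$ by $P$;
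\item in the new tubes, away from the overlaps, replace $H'$ by $Q$;
\item in the overlaps, replace $H \times H'$ by $Y$.
\end{enumerate}
By Proposition~\ref{prop:ball}, these do not change the manifold $X'$, and the metrics fit together smoothly along product collars. The facets still have product collars.

In each of the three cases the other factor is nonpositively curved. These factors are, respectively, $L^+$ with the sets $L_\Sigma \times \Int H'$ removed, the exterior of the tubes in $\Sigma$, and $L_\Sigma$. So the positive curvature now lies in the products of these factors with the holes of $P$, the holes of $Q$, and the tubes of $Y$.

Each hole of $P$ or $Q$ belongs to exactly one tube of $Y$, and is thereby identified with the hole of that tube. With these identifications, the pieces are glued by the identity on their hole factors. They therefore form disjoint product tubes around an embedded submanifold $L'$.

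If $L$ meets $\partial X$, then the pieces in (1) meet $\partial X'$. If $\Sigma$ meets a third facet, then so do the pieces in (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
Start with $L = \emptyset$, and number the facets so that $F_1$, $F_2$ and $F_3$ share a vertex. Apply Lemma~\ref{lem:merge} repeatedly, until one facet remains. We obtain the rounding of $X$, with a metric that has a product collar and is nonpositively curved off a submanifold meeting the boundary. The boundary is totally geodesic. It is therefore nonpositively curved off its intersection with that submanifold, which is a nonempty link.
\end{proof}

\section{Concluding Remarks}

The metrics in Theorems~\ref{thm:main} and \ref{thm:complement} in fact have nonpositive curvature operator. The terms added to the curvature in Lemmas~\ref{lem:subtract} and \ref{lem:square} are nonpositive as quadratic forms on all $2$--vectors, and the estimate in Lemma~\ref{lem:fill} holds on all $2$--vectors as well. Every other step uses only surfaces, products and totally geodesic submanifolds.

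\subsection{Questions}

For $n \geq 3$, our manifolds contain many flat planes, coming from the product collars and tubes. We do not know how to remove them.

\begin{question}
Is every closed smooth manifold of dimension at least two the quotient of a closed manifold of strictly negative curvature by a finite group of isometries?
\end{question}

The Hadamard manifold in Corollary~\ref{cor:quotient} depends on $M$. In \cite{HLMW}, by contrast, all the groups have finite index in a single lattice, and Panov and Petrunin \cite{PP} ask for the analogue in $\mathbb H^n$. This too has a variable curvature form.

\begin{question}
For each $n$, is there a closed, nonpositively curved Riemannian $n$--orbifold such that every closed, connected, orientable smooth $n$--manifold is the underlying space of one of its finite covers?
\end{question}

\end{document}
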